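\documentclass[aps,pre,onecolumn,notitlepage,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Extending the attraction area of the global minimum to the largest possible radius\\ in the Sherrington-Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimization of a quadratic functional of $N$ binary variables with a Gaussian random matrix. Karandashev and Kryzhanovsky proposed to enlarge the attraction area of the global minimum by transforming the matrix. We prove that a nonlinear transformation of the local field brings the radius of this area arbitrarily close to its upper limit $N/2$. For any $\varepsilon,\delta>0$ there is a deterministic iteration of cost $O(N^2)$ that carries almost every configuration within distance $(1-\varepsilon)N/2$ of the global minimum to within distance $\delta N$ of it. The same iteration serves all sufficiently deep minima at once. We also find the exact limiting depth of the global minimum after any polynomial transformation of the matrix, and show that every nonlinear polynomial displaces it by a distance of order $N$.
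\end{abstract}

\maketitle

\section{Introduction}
A random search minimizes a quadratic functional of binary variables by running a descent, such as the Hopfield dynamics \cite{Hopfield}, from many random configurations. Its chance of success is the share of the configuration space that is attracted to the global minimum. Karandashev and Kryzhanovsky \cite{KK} proposed to increase this share by descending first over the surface built on a power of the matrix (the DDK algorithm; see also \cite{KK2}). They argued that the global minimum becomes deeper and moves little. In experiments with $N=100$ they gained a factor of about $10^3$ for Edwards-Anderson matrices and about $10$ for Sherrington-Kirkpatrick (SK) matrices \cite{SK}. Their argument is heuristic and does not say how large the attraction area can be made.

The goal of this paper is to answer that question for the SK model. We show that the attraction radius can be made arbitrarily close to $N/2$, the distance between two unrelated configurations. For example, if $49\%$ of the spins of the global minimum are flipped at random, a bounded number of multiplications by the matrix suffices to bring $99\%$ of all spins to their correct values.

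Much has been learned about this model since 2011. Following Subag's work on spherical models \cite{Subag}, Montanari \cite{Montanari} and El Alaoui, Montanari and Sellke \cite{AMS} reached any fixed fraction, less than one, of the optimal energy in $O(N^2)$ operations. A quantitative version is given in \cite{Herman}. These algorithms assumed full replica symmetry breaking, which has now been proved \cite{Lopatto,Chen,OpenAI}. They produce some configuration of low energy, with no guarantee on its distance from the global minimum. For finding the global minimum itself, Montanaro \cite{Montanaro} bounded the cost of branch and bound by $O(2^{0.451N})$, and that of its quantum version by $O(2^{0.226N})$.

Optimization from a noisy copy of the optimum is studied in \cite{CohenAddad,Ghoshal}. For an SK matrix, the guarantee of \cite{Ghoshal} for quadratic forms allows an energy loss of order $N/\varepsilon$, where $\varepsilon$ is the overlap of the copy with the optimum. For small $\varepsilon$ this exceeds the whole depth of the minimum. Message passing is used in \cite{AMSsampling} to estimate a Gibbs sample from a noisy copy at high temperature. We know of no earlier result that recovers the global minimum from an arbitrarily small overlap.

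Section II states the main result. Section III collects the basic relations that describe deep minima as $N\to\infty$. Section IV introduces the transformed local field, and Section V proves that it has the required effect. Section VI treats the efficiency of the search and the transformation of \cite{KK}. The limiting description used throughout is proved in the Appendix.

\section{The search algorithm}
Let $T$ be a symmetric $N\times N$ matrix with zero diagonal whose elements $T_{ij}$, $i<j$, are independent Gaussians of mean zero and variance $1/N$. For $S\in\{-1,1\}^N$ put
\begin{equation}
H(S)=\frac12\sum_{i,j}T_{ij}s_is_j .
\end{equation}
The functional of \cite{KK} is $E_1(S)=-2N^{-3/2}H(S)$. Let $S_0$ be its global minimum, defined up to sign. The set of deep configurations is
\[
\cL_\theta=\{S:\ H(S)\ge H(S_0)-\theta N\}.
\]
Distances between configurations are Hamming distances. For real vectors we write $|x|_N^2=N^{-1}\sum_ix_i^2$. ``With high probability'' means with probability tending to one as $N\to\infty$.

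Given a starting configuration $y$, put $x^0=h^0=0$ and compute, for $k=1,\dots,K$,
\begin{equation}\label{iteration}
x^k_i=\sum_{j<k}\bigl[f_{kj}(h^j_i)+y_i\,g_{kj}(h^j_i)\bigr],\qquad
h^k=Tx^k-\sum_{j<k}b_{kj}x^j .
\end{equation}
The result is the configuration $\sgn x^K$. Here the $b_{kj}$ are numbers, the $f_{kj}$ are odd functions, and the $g_{kj}$ are even functions. All the functions belong to $C_b^1$, the class of bounded functions with a bounded continuous derivative. For fixed $K$ the cost is $O(N^2)$ arithmetic operations and $O(N)$ evaluations of these functions.

The \emph{$\delta$-attraction area} of $S$ is the set of those $y$ for which the result lies within distance $\delta N$ of $S$.

\begin{theorem}\label{main}
Let $0<\varepsilon<1$ and $0<\delta<1/2$. There are constants $\theta,c>0$ and an iteration \eqref{iteration}, all independent of $N$ and $T$, for which the following holds with high probability. For every $S\in\cL_\theta$, and in particular for $S_0$, the $\delta$-attraction area of $S$ contains all but a fraction $e^{-cN}$ of the ball of radius $(1-\varepsilon)N/2$ around $S$.
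\end{theorem}

No algorithm can achieve the radius $(1+\varepsilon)N/2$. The balls of this radius around $S_0$ and $-S_0$ each contain almost the whole space, whereas the two attraction areas are disjoint.

\section{Basic relations}
\subsection{The Parisi diffusion}
For a nonnegative, nondecreasing, integrable function $\gamma$ on $[0,1)$, let $\Phi$ solve
\begin{equation}\label{pde}
\Phi_t+\tfrac12\bigl(\Phi_{xx}+\gamma(t)\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=|x|.
\end{equation}
From now on $\gamma$ is the minimizer of $\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt$, and $H_*$ is the minimal value. Let $(B_t)_{t\ge0}$ be a Brownian motion with filtration $(\cF_t)$, and put
\begin{equation}
dX_t=\gamma(t)m_t\,dt+dB_t,\quad X_0=0,\qquad m_t=\Phi_x(t,X_t),\qquad u_t=\Phi_{xx}(t,X_t).
\end{equation}
We use four known results.
\begin{enumerate}
\item[(i)] $H(S_0)/N\to H_*$ in probability \cite{AC}.
\item[(ii)] For $t<1$ the function $\Phi(t,\cdot)$ is even, $|\Phi_x|<1$ and $\Phi_{xx}>0$. For every $\tau<1$, all $x$-derivatives of positive order are bounded and continuous on $[0,\tau]\times\mathbb R$ (\cite{CHL}; Sec.~3.1 of \cite{Chen}).
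\item[(iii)] The function $\gamma$ is continuous and strictly increasing, and $\gamma(0)=0$ (Theorem 1.3 of \cite{Chen}; see also \cite{OpenAI}).
\item[(iv)] Consequently \cite{AMS}, $dm_t=u_t\,dB_t$, $\E m_t^2=t$ and $\E u_t^2=1$. The limit $m_1$ takes the values $\pm1$, and $\E[m_1B_1]=H_*$.
\end{enumerate}
It\^o's formula gives
\begin{equation}\label{du}
du_t=-\gamma(t)u_t^2\,dt+\Phi_{xxx}(t,X_t)\,dB_t ,
\end{equation}
so $\E u_t$ has derivative $-\gamma(t)$. Since $\E|m_1-m_t|=\E(1-m_1m_t)=1-t$, H\"older's inequality with exponents $4$ and $4/3$ yields
\[
\int_t^1\E u_s\,ds=\E[(B_1-B_t)(m_1-m_t)]=O\bigl((1-t)^{5/4}\bigr).
\]
Hence $\E u_t\to0$ as $t\to1$, and
\begin{equation}\label{chi}
\E u_t=\chi(t):=\int_t^1\gamma(s)\,ds,\qquad \chi(0)=u_0=1 .
\end{equation}

\subsection{The matrix seen from a deep minimum}
Let $\nu$ be a random sign with mean $\varepsilon$, independent of $B$, and put $Y=\nu m_1$. The variable $m_1$ will represent a spin of the minimum, and $Y$ the same spin of the starting configuration. Let $\cH$ be the space of square-integrable functions of $(B,\nu)$, with $\langle F,G\rangle=\E[FG]$ and norm $\|\cdot\|$.

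By (iv), the map $\alpha\mapsto\int_0^1\alpha\,dm$ is an isometry of $L^2(0,1)$ onto a subspace $\cM$ of $\cH$. Every $F\in\cH$ therefore has a decomposition
\begin{equation}
F=\int_0^1\alpha_F\,dm+F^\circ,\quad F^\circ\perp\cM,\qquad
v_F(s):=\langle F,m_s\rangle=\int_0^s\alpha_F(r)\,dr .
\end{equation}
We call the deterministic function $\alpha_F$ the profile of $F$. Fix any linear isometry $\iota$ of $\cM^\perp$ into $L^2(1,\infty)$, and define
\begin{equation}\label{ell}
\ell F=\int_0^1\alpha_F\,dB+\int_1^\infty(\iota F^\circ)\,dB,\qquad \cT=\ell+\ell^* .
\end{equation}
The operator $\ell$ is an isometry with Gaussian values, and $\ell m_t=B_t$. The operator $\cT$ plays the role of the matrix, in the following sense.

A \emph{program} is a finite list of vectors. Each of them is an input, or the product of $T$ with an earlier vector, or a $C^1$ function with bounded gradient applied coordinatewise to earlier vectors. The \emph{output} is the average over the coordinates of a function $\varphi$ of these vectors, where $|\varphi(x)-\varphi(x')|\le C(1+|x|+|x'|)|x-x'|$. A program is \emph{symmetric} if its coordinatewise functions are odd and $\varphi$ is even under a simultaneous change of sign of all arguments. The iteration \eqref{iteration} is of this kind, because $y\,g(h)=\sin(\pi y/2)g(h)$ for $y=\pm1$.

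Suppose that $\|T\|\le3$, which holds with high probability, and that the inputs are bounded in $|\cdot|_N$. By induction, all vectors and the output are then bounded. They are also Lipschitz functions of the inputs and of $T$ in operator norm, with constants independent of $N$. A program can equally be run on elements of $\cH$, with a bounded operator in place of $T$ and $\E$ in place of the average, and the same bounds hold there.

Let $\boldsymbol\nu$ consist of $N$ independent copies of $\nu$, and let $\boldsymbol\nu S$ be the coordinatewise product.

\begin{proposition}\label{transfer}
Fix a symmetric program with two inputs. Let $O_N(S,y)$ be its output, and let $O_\infty$ be its output for the inputs $(m_1,Y)$ and the operator $\cT$. For every $r>0$ there is $\theta>0$ such that, with high probability,
\[
\max_{S\in\cL_\theta}\E_{\boldsymbol\nu}\bigl|O_N(S,\boldsymbol\nu S)-O_\infty\bigr|\le r .
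\]
\end{proposition}

The proof is in the Appendix. Our task is now to compute $m_1$ from $Y$ in the space $\cH$.

\section{Transformation of the local field}
Let $\cH_*$ be the Hilbert space of those $F\in\cH$ for which
\[
\|F\|_*^2=\|F\|^2+\int_0^1\gamma(s)\alpha_F(s)^2\,ds<\infty .
\]
The path $t\mapsto m_t$ is continuous in $\cH_*$ on the closed interval $[0,1]$. For $F\in\cH_*$ define the \emph{transformed field}
\begin{equation}\label{Lambda}
\Lambda F=\ell F+\int_0^1\gamma(s)\alpha_F(s)m_s\,ds=\int_0^1\alpha_F\,dX+\ell F^\circ .
\end{equation}
It is the sum of a Gaussian variable and a bounded one. By \eqref{chi}, $\|\Lambda F\|\le2\|F\|_*$.

Since $\Lambda m_t=X_t$, each $m_t$ solves the equation $F=\Phi_x(t,\Lambda F)$. These are equations of the generalized Thouless-Anderson-Palmer type \cite{TAP,CPS}. They belong to a family of smoothed energy surfaces, and their solutions $m_t$ lead from $m_0=0$ to the minimum $m_1$. We shall follow this path with the help of $Y$. First we need a rule of integration by parts and a way to compute $\Lambda$.

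Let $f\in\cH$ have $\alpha_f=0$ on $(\tau,1)$, where $\tau<1$. Denote by $\partial_f$ the derivative along the deterministic shift that adds $v_f(s)$ to $X_s$ for $s\le1$, and $\int_1^s\iota f^\circ$ to $B_s-B_1$ for $s\ge1$. Then
\begin{equation}
\partial_f\Lambda F=\langle f,F\rangle,\qquad \partial_fm_s=v_f(s)u_s\quad(s<1).
\end{equation}

\begin{lemma}\label{ibp}
Let $G$ be a functional of $(X_s)_{s\le\tau}$ and $(B_s-B_1)_{s\ge1}$, continuously differentiable along this shift, with $G$ and $\partial_fG$ square-integrable. Then
\begin{equation}\label{ibpformula}
\E[G\,\Lambda f]=\E[\partial_fG]+\E\Bigl[G\Bigl(\gamma(\tau)v_f(\tau)m_\tau-\int_0^\tau v_f(s)m_s\,d\gamma(s)\Bigr)\Bigr].
\end{equation}
If $v_f(\tau)=0$, then $G$ may also depend in any measurable way on $\nu$ and $(X_s)_{s\ge\tau}$, which the shift leaves fixed.
\end{lemma}

\begin{proof}
By \eqref{pde}, $d\Phi(s,X_s)=m_s\,dX_s-\frac12\gamma m_s^2\,ds$. Girsanov's theorem therefore gives the density of $(X_s)_{s\le\tau}$ with respect to the Wiener measure:
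\[
\exp\Bigl(\int_0^\tau\gamma(s)\,d\Phi(s,X_s)\Bigr)
=\exp\Bigl(\gamma(\tau)\Phi(\tau,X_\tau)-\int_0^\tau\Phi(s,X_s)\,d\gamma(s)\Bigr).
\]
Apply Gaussian integration by parts to the product of $G$ and this density. The inner bracket in \eqref{ibpformula} is the derivative of the exponent. For the last assertion, recall that the conditional law of $(X_s)_{s\ge\tau}$ given the past depends only on $X_\tau$, which is not shifted.
\end{proof}

\begin{lemma}\label{operations}
Let $g\in C_b^1$. The maps $F\mapsto g(\Lambda F)$ and $F\mapsto Yg(\Lambda F)$ are continuous from $\cH_*$ to $\cH_*$, and
\begin{gather}
|\alpha_{g(\Lambda F)}(s)|\le\|g'\|_\infty\Bigl(\chi(s)|\alpha_F(s)|+\int_s^1\gamma|\alpha_F|\,dr\Bigr)\quad\text{for a.e. }s,\label{profile}\\
(\cT-\Lambda)\,g(\Lambda F)=\E[g'(\Lambda F)]\,F,\qquad
(\cT-\Lambda)\bigl(Yg(\Lambda F)\bigr)=\E[Yg'(\Lambda F)]\,F .\label{onsager}
\end{gather}
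\end{lemma}

\begin{proof}
Let $D_s$ be the Malliavin derivative with respect to $B$. The Clark-Ocone formula \cite{Nualart} gives $\alpha_G(s)=\E[u_sD_sG]$. For $s<r<1$ we have $D_sm_r=u_r\exp(\int_s^r\gamma u)\ge0$ and $\E[u_sD_sm_r]=\alpha_{m_r}(s)=1$. If $\alpha_F$ vanishes near $1$, then
\[
D_s\Lambda F=\alpha_F(s)+\int_s^1\gamma(r)\alpha_F(r)D_sm_r\,dr .
\]
Together with \eqref{chi}, this proves \eqref{profile} for such $F$. It also proves the same bound, increased by $\|g\|_\infty$, for $m_rg(\Lambda F)$ with $r<1$. Convergence in $\cH$ implies convergence of profiles in $L^2(0,1)$. Truncating $\alpha_F$ and letting $r\to1$ thus extends both bounds to all $F\in\cH_*$ and to $r=1$.

For each of these variables $G$, the bounds give $\int_\tau^1\gamma\alpha_G^2\,ds\le C_g\chi(\tau)(1+\|F\|_*^2)$. The weight $\gamma$ is bounded on $[0,\tau]$, and $\chi(\tau)\to0$ as $\tau\to1$. So $g(\Lambda F)$ and $m_rg(\Lambda F)$, which are continuous functions of $(F,r)\in\cH_*\times[0,1]$ with values in $\cH$, are also continuous with values in $\cH_*$. The profile of $Yg(\Lambda F)$ is $\varepsilon$ times that of $m_1g(\Lambda F)$. This proves the continuity assertions.

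Next suppose that $\alpha_F=0$ on $(r,1)$ with $r<1$, and let $G$ be $g(\Lambda F)$ or $m_rg(\Lambda F)$. Then $\alpha_G=0$ on $(r,1)$. For $f$ as in Lemma~\ref{ibp} with $\tau\ge r$,
\[
\langle(\cT-\Lambda)G,f\rangle=\E[G\,\ell f]-\int_0^\tau\gamma\alpha_Gv_f\,ds
=\E[G\,\Lambda f]-\int_0^\tau\gamma\,d(v_fv_G)=\E[\partial_fG].
\]
Such $f$ are dense in $\cH$. We obtain the first identity in \eqref{onsager}, and also
\[
(\cT-\Lambda)\bigl(m_rg(\Lambda F)\bigr)=\E[m_rg'(\Lambda F)]F+\E[u_rg(\Lambda F)]m_r .
\]
The last term tends to zero as $r\to1$, by \eqref{chi}. Replacing $m_1$ by $Y$ multiplies both sides by $\varepsilon$. Continuity removes the restriction on $F$.
\end{proof}

Consider all finite sequences
\begin{equation}\label{limititeration}
F_0=0,\qquad F_k=\sum_{j<k}\bigl[f_{kj}(\Lambda F_j)+Yg_{kj}(\Lambda F_j)\bigr]
\end{equation}
with odd $f_{kj}$ and even $g_{kj}$ in $C_b^1$, and put
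\begin{equation}\label{bkj}
b_{kj}=\E\bigl[f_{kj}'(\Lambda F_j)+Yg_{kj}'(\Lambda F_j)\bigr].
\end{equation}
By \eqref{onsager}, the iteration \eqref{iteration} run with $Y$ and $\cT$ gives exactly $x^k=F_k$ and $h^k=\Lambda F_k$.

The members of such sequences form a linear space, since two sequences can be concatenated. Let $\cV$ be its closure in $\cH_*$. By Lemma~\ref{operations},
\begin{equation}\label{closed}
F\in\cV\ \Longrightarrow\ f(\Lambda F)\in\cV\ \text{ and }\ Yg(\Lambda F)\in\cV
\end{equation}
for all odd $f$ and even $g$ in $C_b^1$.

\section{Validation of the algorithm}
The main step is to show that the iteration cannot get stuck at any point of the path.

\begin{proposition}\label{step}
If $0\le q<1$ and $m_q\in\cV$, then $m_t\in\cV$ for all $t>q$ close enough to $q$.
\end{proposition}

We take the best approximation to $m_t$ in a suitable norm and show that, unless its error is zero, one more step would improve it. Subsections A--C contain the proof.

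\subsection{The best approximation}
Put $t_*=(1+q)/2$, and let $L$ be the supremum of $\Phi_{xx}$ on $[0,t_*]\times\mathbb R$. Fix $\tau\in(t_*,1)$ with
\begin{equation}\label{tau}
6L\chi(\tau)\le1 .
\end{equation}
Let $\cH_q=\{e\in\cH_*:\ v_e=0\text{ on }[0,q]\}$. Split each $e\in\cH_q$ as
\[
e=e_1+e_2,\qquad e_2=z\,(m_\tau-m_q)+\int_\tau^1\alpha_e\,dm,\qquad z=\frac{v_e(\tau)}{\tau-q}.
\]
Then $e_1\perp e_2$, and the continuous function $v=v_{e_1}$ vanishes outside $(q,\tau)$. Define
\[
a^2=\int_\tau^1\gamma\alpha_e^2\,ds,\qquad V^2=\int_q^\tau v^2\,d\gamma,\qquad
I=\int_q^\tau|v|\,d\gamma,\qquad \cN^2=a^2+V^2+z^2 ,
\]
and
\begin{equation}
J(e)=\|e\|^2+\kappa_1a^2+\kappa_2V^2+\kappa_3z^2 .
\end{equation}
The weights $\kappa_i\ge1$ will be chosen independently of $t$. The form $J$ is the square of a Hilbert norm on $\cH_q$ equivalent to $\|\cdot\|_*$.

Below, $C$ and the constants in $O(\cdot)$ depend only on $q,\tau,\varepsilon$. They do not depend on $t$ or on the weights. The symbol $o(\cN)$ denotes a quantity bounded by $\cN$ times a factor that tends to zero as $t\downarrow q$ with the weights fixed. Note that $I\le CV$ and $\|e_2\|_*\le C(a+|z|)$.

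For $t\in(q,t_*)$ let $e=m_t-F$ minimize $J$ on the closed affine set $(m_t-\cV)\cap\cH_q$. This set contains $m_t-m_q$. Hence $\|e\|_*\to0$ and $\|F-m_q\|_*\to0$ as $t\downarrow q$.

The minimizer is $J$-orthogonal to $\cV\cap\cH_q$, and in particular to $F-m_q$. The three weighted terms of that inner product are $o(\cN)$, so $\langle e,F-m_q\rangle=o(\cN)$. Since $\langle e_1,m_q\rangle=0$, we get
\begin{equation}\label{mu}
\mu:=\langle e_1,F\rangle=\langle e,F-m_q\rangle-\langle e_2,F-m_q\rangle=o(\cN).
\end{equation}

\subsection{One step in the transformed field}
Put $\xi=\Lambda F$ and $\eta=\Lambda e$, so that $\xi+\eta=X_t$. Put also $\Delta=\|e_1\|^2$, $\partial=\partial_{e_1}$ and
\[
\Theta=\Lambda e_2-\int_q^\tau v(s)m_s\,d\gamma(s).
\]
Then
\begin{equation}\label{theta}
\partial\xi=\mu,\qquad \partial\eta=\Delta,\qquad
\partial\Theta=-\int_q^\tau v(s)^2u_s\,d\gamma(s),\qquad \|\Theta\|\le C(I+a+|z|).
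\end{equation}
For a smooth function $U(\xi,\eta)$ write $RU=\eta U-\Delta U_\eta$. Apply Lemma~\ref{ibp} with $f=e_1$ to a product $GU$, and use $\eta=\Lambda e_1+\Lambda e_2$. This gives
\begin{equation}\label{stein}
\E[G\,RU]=\E\bigl[U\,\partial G+GU\Theta+\mu\,GU_\xi\bigr].
\end{equation}
All variables to which we apply this formula have finite moments of every order.

Let $\phi=\Phi_x(t,\cdot)$, and let $P_s$ denote convolution with the centered Gaussian of variance $s$. Our new estimate of $m_t$ is $\psi(\xi)$, where $\psi=P_\Delta\phi$. It belongs to $\cV$ by \eqref{closed}. Define
\[
Q(\xi,\eta)=\int_0^1\bigl(P_{(1-\rho^2)\Delta}\phi'\bigr)(\xi+\rho\eta)\,d\rho .
\]
We have $0\le Q\le L$, and the derivatives of $Q$ are bounded uniformly in $t$. As $t\downarrow q$ we have $\xi\to X_q$ and $\eta\to0$ in $\cH$, and $\Delta\to0$. Thus $Q\to u_q$ in $\cH$. Integrating the $\rho$-derivative of $(P_{(1-\rho^2)\Delta}\phi)(\xi+\rho\eta)$ gives $RQ=\phi(\xi+\eta)-\psi(\xi)$. The new error is therefore
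\[
e':=m_t-\psi(\xi)=RQ .
\]

Differentiating the identity for $RQ$ in $\eta$ gives $u_t=Q+\eta Q_\eta-\Delta Q_{\eta\eta}$. Also,
\[
R^2(Q^2)=(\eta^2-\Delta)Q^2-4\Delta\eta QQ_\eta+2\Delta^2(Q_\eta^2+QQ_{\eta\eta}).
\]
These two formulas imply the pointwise relation
\begin{equation}\label{pointwise}
(RQ)^2=R^2(Q^2)+\Delta(2Qu_t-Q^2)-\Delta^2Q_\eta^2\le R^2(Q^2)+\Delta u_t^2 .
\end{equation}
Using \eqref{stein} with $G=1$ and with $G=\Theta$, we find for $U=Q^2$ that
\[
\E[R^2U]=\E\bigl[U\,\partial\Theta+U\Theta^2+2\mu\Theta U_\xi+\mu^2U_{\xi\xi}\bigr].
\]
Uniformly in $s\in[q,\tau]$, $\E[Q^2u_s]$ tends to $\E[u_q^2u_s]$, which is positive and continuous. So there is $c_0=c_0(q,\tau)>0$ with $\E[Q^2u_s]\ge4c_0$ for $t$ close to $q$. Now \eqref{mu}, \eqref{theta}, \eqref{pointwise}, $\E u_t^2=1$ and $\Delta\le\|e\|^2$ yield
\begin{equation}\label{gain}
\|e'\|^2\le\|e\|^2-4c_0V^2+C(I^2+a^2+z^2)+o(\cN^2).
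\end{equation}
The negative term comes from the growth of $\gamma$. It remains to compensate for the positive one.

\subsection{Correction by the starting configuration}
For $s\in[q,\tau]$ put
\[
\omega(s)=\int_q^s\E[u_qu_r^2]\,dr,\qquad
c(s)=\E[u_qu_s]=1-\int_q^s\gamma(r)\,\E[u_qu_r^2]\,dr ,
\]
where the last equality follows from \eqref{du}. Thus $\omega$ is strictly increasing, and $c(s)<1$ for $s>q$. The martingale property gives $\E[u_q(m_s-m_q)m_r]=\omega(\min(s,r))$ for $r\ge q$. Let $A=\int_\tau^1\gamma\alpha_e\,ds$, so that $|A|\le\sqrt{\chi(\tau)}\,a$.

Apply \eqref{stein} with $G=m_s-m_q$ and $U=Q$, and then replace $Q$ by $u_q$. Uniformly in $s\in[q,\tau]$,
\begin{equation}\label{overlap}
\langle e',m_s-m_q\rangle=(c(s)+o(1))v(s)+A\omega(s)-\int_q^\tau\omega(\min(s,r))v(r)\,d\gamma(r)+O(|z|)+o(\cN).
\end{equation}
We remove the term $A\omega(s)$ with the help of $Y$. Since $X_q=\Lambda m_q$, \eqref{closed} shows that $\cV$ contains
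\[
w=u_q\,(Y/\varepsilon-m_q).
\]
This variable satisfies $\E[w|\cF_q]=0$, $v_w=\omega$ on $[q,\tau]$, $0\le\alpha_w\le L$ and $\partial w=0$.

The space $\cV$ also contains every odd square-integrable function of $X_q$. Indeed, such a function is a limit in $\cH$ of odd $C_b^1$ functions of $X_q$, and the norms $\|\cdot\|$ and $\|\cdot\|_*$ are equivalent on $\cF_q$-measurable variables. Now $\xi=X_q+\int_q^1\alpha_F\,dX+\ell F^\circ$. By the Markov property and the symmetry $B\to-B$, the variable $\E[\psi(\xi)|\cF_q]$ is an odd function of $X_q$. Hence
\begin{equation}
\tilde e=e'-\E[e'|\cF_q]-\lambda w,\qquad \lambda=\frac{\langle e',m_\tau-m_q\rangle}{\omega(\tau)},
\end{equation}
belongs to $(m_t-\cV)\cap\cH_q$. Denote its characteristics by $\tilde z,\tilde v,\tilde a$. The choice of $\lambda$ gives $\tilde z=0$. Putting $s=\tau$ in \eqref{overlap}, we get
\begin{equation}\label{lambda}
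\lambda=A-\int_q^\tau\frac{\omega(r)}{\omega(\tau)}v(r)\,d\gamma(r)+O(|z|)+o(\cN).
\end{equation}
We compare $\tilde e$ with $e$ in each of the three remaining terms of $J$.

First, \eqref{stein} with $G=w$ gives $|\langle e',w\rangle|\le C(\|\Theta\|+|\mu|)$. Since $\|\tilde e\|\le\|e'-\lambda w\|$, it follows from \eqref{gain} and \eqref{lambda} that
\begin{equation}\label{one}
\langle e,\tilde e-e\rangle\le\tfrac12\bigl(\|\tilde e\|^2-\|e\|^2\bigr)\le-2c_0V^2+C(I^2+a^2+z^2)+o(\cN^2).
\end{equation}

Second, on $(\tau,1)$ we have $\alpha_F=-\alpha_e$ and $\alpha_{\tilde e}=-\alpha_{\psi(\xi)}-\lambda\alpha_w$. From \eqref{profile}, \eqref{lambda} and \eqref{tau},
\[
\tilde a\le2L\chi(\tau)a+L\sqrt{\chi(\tau)}\,|\lambda|\le\tfrac12a+C(I+|z|)+o(\cN).
\]
Consequently
\begin{equation}\label{two}
\int_\tau^1\gamma\alpha_e(\alpha_{\tilde e}-\alpha_e)\,ds\le a(\tilde a-a)\le-\tfrac14a^2+C(I^2+z^2)+o(\cN^2).
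\end{equation}

Third, $\tilde v(s)=\langle e',m_s-m_q\rangle-\lambda\omega(s)$ on $[q,\tau]$. When \eqref{overlap} and \eqref{lambda} are substituted, $A$ cancels. The two integrals combine into $-\int_q^\tau\Gamma(s,r)v(r)\,d\gamma(r)$, where
\[
\Gamma(s,r)=\omega(\min(s,r))-\omega(s)\omega(r)/\omega(\tau).
\]
This is the covariance of a Brownian bridge in the time $\omega$, so it is positive semidefinite. Therefore
\begin{equation}\label{three}
\int_q^\tau v(\tilde v-v)\,d\gamma\le-\int_q^\tau(1-c)v^2\,d\gamma+C|z|I+o(\cN^2).
\end{equation}

The minimizer $e$ is $J$-orthogonal to $\tilde e-e$. Add \eqref{one}--\eqref{three} with their weights, include the term $\kappa_3z(\tilde z-z)=-\kappa_3z^2$, and use $2\kappa_2|z|I\le I^2+\kappa_2^2z^2$. With one constant $C$, which we now fix,
\begin{equation}\label{sum}
\begin{split}
0\le{}&-c_0V^2-\int_q^\tau\bigl[c_0+\kappa_2(1-c)\bigr]v^2\,d\gamma+C\kappa_1I^2\\
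&-\bigl(\tfrac14\kappa_1-C\bigr)a^2-\bigl(\kappa_3-C\kappa_1-C\kappa_2^2\bigr)z^2+o(\cN^2).
\end{split}
\end{equation}
Take $\kappa_1=4(C+1)$. The Cauchy-Schwarz inequality gives
\[
I^2\le\int_q^\tau\bigl[c_0+\kappa_2(1-c)\bigr]v^2\,d\gamma\ \int_q^\tau\frac{d\gamma}{c_0+\kappa_2(1-c)} .
\]
Since $c(s)<1$ for $s>q$, the last integral tends to zero as $\kappa_2\to\infty$. Choose $\kappa_2$ so that it is at most $1/(C\kappa_1)$. Finally take $\kappa_3=C\kappa_1+C\kappa_2^2+1$. Then \eqref{sum} becomes
\[
c_0V^2+a^2+z^2\le o(\cN^2),
\]
which forces $\cN=0$ for $t$ close to $q$.

It follows that $e_2=0$, and $\mu=0$ by \eqref{mu}. The continuous function $v$ vanishes almost everywhere with respect to $d\gamma$. Since $\gamma$ is strictly increasing, $v$ vanishes everywhere. Thus
\[
\|e\|^2=\langle e,m_t\rangle-\langle e,F\rangle=v(t)-\mu=0 ,
\]
and $m_t=F\in\cV$. Proposition~\ref{step} is proved.

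\subsection{Proof of Theorem \ref{main}}
The set of $t\in[0,1]$ with $m_t\in\cV$ is closed and contains $0$. By Proposition~\ref{step}, its largest element is $1$. So some sequence \eqref{limititeration} has $\|F_K-m_1\|^2\le\delta/16$. Use its functions and the coefficients \eqref{bkj} in \eqref{iteration}.

Apply Proposition~\ref{transfer} to the output $|x^K-S|_N^2$, with $r=\delta/16$. With high probability, $\|T\|\le3$ and every $S\in\cL_\theta$ satisfies $\E_{\boldsymbol\nu}|x^K(\boldsymbol\nu S)-S|_N^2\le\delta/8$. Fix such $T$ and $S$. By Markov's inequality, $\boldsymbol\nu S$ belongs with probability at least $1/2$ to the set
\[
\mathcal A=\{y:\ |x^K(y)-S|_N\le\sqrt\delta/2\}.
\]
By the Lipschitz property, there is $c'>0$ such that flipping at most $2c'N$ spins of $y$ changes $x^K$ by at most $\sqrt\delta/2$. By concentration of product measures \cite{Ledoux}, $\boldsymbol\nu S$ is within $c'N$ flips of $\mathcal A$, except with exponentially small probability.

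Let $y$ be uniform in the ball of the theorem. The laws of $y$ and $\boldsymbol\nu S$ are both uniform on each sphere around $S$. Both radii are within $c'N/2$ of $(1-\varepsilon)N/2$, except with exponentially small probability. The two configurations can therefore be coupled so that, outside this event, they differ in at most $c'N$ spins. Altogether $|x^K(y)-S|_N^2\le\delta$ with probability at least $1-e^{-cN}$. Each wrong sign contributes at least $1/N$ to this quantity, which proves the theorem.

\section{The efficiency of the algorithm}
\subsection{The probability of finding the global minimum}
Let $h_2(p)=-p\ln p-(1-p)\ln(1-p)$. Since $\ln2-h_2((1-\varepsilon)/2)\le\varepsilon^2\ln2$, Theorem~\ref{main} shows that the $\delta$-attraction area of $S_0$ occupies at least a fraction $e^{-\varepsilon^2N}$ of the space.

This gives a two-stage random search like that of \cite{KK}. The first stage runs \eqref{iteration} from a uniformly random configuration. The second flips each spin independently with probability $\delta$ and then descends over $E_1$. From any point within distance $\delta N$ of $S_0$, the flips alone produce $S_0$ with probability at least $e^{-Nh_2(\delta)}$, and the descent does not leave $S_0$. With high probability over $T$, one start therefore finds the exact global minimum with probability at least
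\begin{equation}
\exp\bigl[-\bigl(\varepsilon^2+h_2(\delta)\bigr)N\bigr].
\end{equation}
The rate in the exponent can be made as small as desired. If the descent is limited to a fixed number of sweeps, one start costs $O(N^2)$ operations.

\subsection{Results for powers of the matrix}
Proposition~\ref{transfer} also describes the transformation of \cite{KK}. Let $p(x)=\sum_{j=0}^kp_jU_j(x/2)$ have degree $k\ge1$, where $U_j$ are the Chebyshev polynomials of the second kind. Let $M$ be $p(T)$ with its diagonal set to zero. As in \cite{KK}, put
\[
E_p(S)=-\frac1{N^2\sigma_M}\sum_{i,j}M_{ij}s_is_j ,
\]
where $\sigma_M$ is the standard deviation of the elements of $M$.

\begin{theorem}\label{powers}
Let $d_j=(j+1)\int_0^1\chi(t)^j\,dt$. Then, in probability,
\begin{equation}\label{depth}
\sqrt N\,E_p(S_0)\to-\sum_{j=1}^kp_jd_j\Big/\Bigl(\sum_{j=1}^kp_j^2\Bigr)^{1/2}.
\end{equation}
If $k\ge2$, there is $c_p>0$ such that, with high probability, $E_p$ has no local minimum within distance $c_pN$ of $S_0$.
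\end{theorem}

\begin{proof}
Standard moment computations for Wigner matrices give $N^{-1}\sum_i(p(T)_{ii}-p_0)^2\to0$ and $N\sigma_M^2\to\sum_{j\ge1}p_j^2$. In computing limits of outputs we may thus replace $MS_0$ by $(p(T)-p_0)S_0$.

From $\ell^*\ell=1$ and the recurrence for $U_j$ we get $U_j(\cT/2)=\sum_{i=0}^j\ell^i(\ell^*)^{j-i}$. By \eqref{chi} and \eqref{ell}, $\ell^*\int\alpha\,dm=\int\chi\alpha\,dm$. Hence $G_j=U_j(\cT/2)m_1$ satisfies
\begin{equation}\label{Gj}
\langle m_1,G_j\rangle=d_j,\qquad G_j=\ell G_{j-1}+\int_0^1\chi^j\,dm .
\end{equation}
The first relation and Proposition~\ref{transfer} prove \eqref{depth}.

Let $G=\sum_{j\ge1}p_jG_j$. We show by induction on $k$ that $G\notin\cM$. For $k=1$ this holds because the projection of $\ell m_1=B_1$ on $\cM$ has squared norm $\int\chi^2<1$. For $k\ge2$, \eqref{Gj} gives $G\in\ell G'+\cM$, where $G'=\sum_{j\ge1}p_jG_{j-1}$ is not in $\cM$ by induction. So $G$ is the sum of an $\cF_1$-measurable variable and the nondegenerate Gaussian $\ell(G')^\circ$, which is independent of $\cF_1$. This completes the induction, and it also shows that $m_1G<0$ with positive probability when $k\ge2$.

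By Proposition~\ref{transfer}, the average of $\min\{1,(s_i^{(0)}(MS_0)_i)_-\}$ then has a positive limit. Here $s_i^{(0)}$ are the spins of $S_0$ and $x_-=\max(-x,0)$. A local minimum $S$ of $E_p$ has $s_i(MS)_i\ge0$ for all $i$. If it lies at distance $n$ from $S_0$, the same average is at most $n/N+2\|M\|\sqrt{n/N}$. Since $\|M\|$ is bounded with high probability, $n/N$ is bounded away from zero.
\end{proof}

Related projections of spin configurations on the eigenvectors of $T$ were computed by nonrigorous methods in \cite{DS,BCKP}.

The substitution $x=\chi(t)$ shows that $d_j$ is the mean of the strictly increasing function $1/\gamma(\chi^{-1}(x))$ under the density $(j+1)x^j$. So $d_j$ strictly increases with $j$. The polynomial $x^k$ has nonnegative coefficients $p_j$, and \eqref{depth} therefore shows that every power $k\ge2$ deepens $S_0$. This confirms the effect found in \cite{KK}. The greatest deepening in degree $k$ is attained at $p_j\propto d_j$, and for $k\ge2$ its factor exceeds $\sqrt k$.

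For $k=2$, the estimate of \cite{KK} amounts to $d_2=d_1^2$. In fact $d_2<d_1^2$. To see this, write $\chi=\int\chi_r\,d\gamma(r)$ with $\chi_r(t)=1-\max(t,r)$. For $0<r<1$,
\[
3\int_0^1\chi_r^2\,dt=(1-r)^2(1+2r)<(1-r^2)^2=\Bigl(2\int_0^1\chi_r\,dt\Bigr)^2,
\]
and Minkowski's inequality gives the claim.

\section{Discussion}
Theorems~\ref{main} and~\ref{powers} separate two ways of transforming the problem. A polynomial of the matrix can make $S_0$ as deep as we like. However, the first stage of the DDK algorithm ends at least $c_pN$ flips away from $S_0$, even when it is started at $S_0$. The iteration \eqref{iteration} comes within $\delta N$ flips for any prescribed $\delta$, and it does so from a radius arbitrarily close to $N/2$.

Two properties of the SK model are responsible. The identity $\E u_t^2=1$ keeps the error from growing at first order, and the strict growth of $\gamma$ reduces it at second order. The starting configuration is needed only to cancel one term in \eqref{overlap}. Its weakness changes only the constant $C$, which the weights in $J$ absorb. This is why any positive overlap suffices.

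The results are asymptotic in $N$ and concern Gaussian SK matrices. They do not cover the Edwards-Anderson model. The proof shows that the iteration exists, but it gives no bound on the number of steps $K(\varepsilon,\delta)$. We also do not know whether the last $\delta N$ errors can be corrected in polynomial time.

\appendix*
\section{The limiting description of deep minima}
To prove Proposition~\ref{transfer}, we show that all deep configurations look alike and then construct one whose statistics are known.

\subsection{All deep configurations look alike}
Put $T^S_{ij}=s_is_jT_{ij}$. The next proof uses the log-concavity of the law of the matrix given a Gibbs sample. This observation appears, for example, in \cite{AL}.

\begin{lemma}\label{rigidity}
Let $\Psi_N$ be real functions of a matrix that are $L_0$-Lipschitz in operator norm. For every $r>0$ there is $\theta>0$ such that, with high probability, $|\Psi_N(T^S)-\Psi_N(T^{S'})|\le r$ for all $S,S'\in\cL_\theta$.
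\end{lemma}

\begin{proof}
Given $T$, draw $S$ with the Gibbs probability $e^{\beta H(S)}/Z$. The map $T\mapsto T^S$ preserves both $Z$ and the law of $T$ when $S$ is fixed. So for the random $S$, the matrix $T^S$ has density $2^Ne^{\beta H(1,\dots,1)}/Z$ with respect to the law of $T$. This density is log-concave, because $\ln Z$ is convex in $T$. Gaussian concentration remains valid after multiplication by a log-concave density \cite{Ledoux}.

In the standard Gaussian coordinates $\sqrt NT_{ij}$, the function $\Psi_N$ is $L_0\sqrt{2/N}$-Lipschitz. Hence $\Psi_N(T^S)$ differs from its mean $\bar\Psi_N$ by more than $r/2$ with probability at most $2e^{-2c_1N}$, where $c_1=r^2/(32L_0^2)$ does not depend on $\beta$. By Markov's inequality, with high probability over $T$,
\begin{equation}\label{bad}
\text{the Gibbs weight of }\{S:|\Psi_N(T^S)-\bar\Psi_N|>r/2\}\text{ is less than }e^{-c_1N}.
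\end{equation}

Next we bound the weight of a deep configuration from below. Let $S,S'$ be independent Gibbs samples for the same $T$, and put $\varrho=N^{-1}\sum_is_is_i'$. Gaussian integration by parts and the usual bound for a Gaussian maximum give
\[
\tfrac12\beta N(1-\E\varrho^2)=\E H(S)\le\E H(S_0)\le N .
\]
Thus $\E(1-|\varrho|)/2\le1/\beta$. The entropy of $S$ given $T$ equals its entropy given $T$ and $S'$. Describe $S$ by its distance from $S'$ and its position on the sphere of that radius. By concavity of $h_2$, the mean entropy is at most $\ln(N+1)+Nh_2(1/\beta)$ for $\beta\ge2$.

The quantity $\ln Z-\beta H(S_0)$ does not exceed the Gibbs entropy, and its fluctuations are $O(\beta\sqrt N)$ by Gaussian concentration. So, with high probability, every $S\in\cL_\theta$ has weight at least
\[
\exp\bigl[-N\bigl(h_2(1/\beta)+\beta\theta+o(1)\bigr)\bigr].
\]
Choose $\beta$ and then $\theta$ so that $h_2(1/\beta)+\beta\theta<c_1$. No member of $\cL_\theta$ can then belong to the set in \eqref{bad}.
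\end{proof}

\subsection{A reference configuration}
We use the state evolution theorem for message passing \cite{Bolthausen,BM,JM,WZF} in the following form. Let $\ell'$ be a linear isometry of $\cH$ into a subspace of centered, jointly Gaussian variables. Let $\zeta$ be a finite random vector with all moments finite, independent of the range of $\ell'$. Run a program on $N$ independent copies of $\zeta$, independent of $T$. Then its output converges in probability to its output for the input $\zeta$ and the operator $\ell'+\ell'^*$.

To match this with the usual statement, let $F_1,\dots,F_k$ be the variables that have already been multiplied by the operator. By induction, each variable $G$ of the program is a $C^1$ Lipschitz function $g(\zeta,\ell'F_1,\dots,\ell'F_k)$. Gaussian integration by parts gives $\ell'^*G=\sum_j\E[\partial_jg]F_j$. This is the Onsager term, and $\ell'G$ is the Gaussian iterate. If $G$ is a linear combination of the $F_j$, the Lipschitz property lets us replace its product by the same combination of earlier products. No nondegeneracy assumption is therefore needed.

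The next construction is a version of the incremental algorithm of \cite{Montanari,AMS}. Obtain $\ell_n$ from \eqref{ell} by translating the whole integrand to the right by $1/n$. Then
\[
\ell_nm_s=B_{s+1/n}-B_{1/n},
\]
and the range of $\ell_n$ is independent of $\nu$ and $\cF_{1/n}$. Translations on $L^2(0,\infty)$ and their adjoints are strongly continuous, so $\cT_n=\ell_n+\ell_n^*$ converges strongly to $\cT$.

Consider all programs run with $\cT_n$ whose inputs are finitely many values $B_s$, $s\le1/n$. Their variables are stable under smooth Lipschitz functions. Their closure $\mathcal R$ in $\cH$ is thus the $L^2$ space of the $\sigma$-field they generate. By the formula for the Onsager term, $\mathcal R$ is also stable under $\ell_n$. Suppose that $\mathcal R$ contains $B_s$ for $s\le j/n<1$. Then it contains $m_s$ and $\ell_nm_s$ for these $s$, and hence $B_s$ for $s\le(j+1)/n$. By induction, $m_1\in\mathcal R$.

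Given $r'>0$, choose a program variable $F$ with $\|F-m_1\|<r'$. Let $x$ be the corresponding $N$-vector, and put $\hat S=\sgn x$. It is independent of $\boldsymbol\nu$, and
\[
|\hat S-x|_N^2\to\E(|F|-1)^2<r'^2 .
\]
Run the program of Proposition~\ref{transfer} on the inputs $x$ and $\sin(\pi\boldsymbol\nu/2)\sin(\pi x/2)$, and apply state evolution to the combined program. By the Lipschitz property, with high probability $O_N(\hat S,\boldsymbol\nu\hat S)$ is within $O(r')$ of the output for $(m_1,Y)$ and $\cT_n$. The constant does not depend on $n$, and the latter output tends to $O_\infty$ as $n\to\infty$.

The same reasoning applies to the output $H(S)/N$, whose limiting value is
\[
\tfrac12\langle m_1,\cT m_1\rangle=\E[m_1B_1]=H_* .
\]
Given $r,\theta>0$, take $n$ large and $r'$ small. Since outputs are bounded when $\|T\|\le3$, result (i) of Section III shows that with high probability
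\begin{equation}\label{reference}
\hat S\in\cL_\theta,\qquad \E_{\boldsymbol\nu}\bigl|O_N(\hat S,\boldsymbol\nu\hat S)-O_\infty\bigr|\le r/2 .
\end{equation}

\subsection{Proof of Proposition \ref{transfer}}
For $\|T\|\le3$ put $\Psi_N(T)=\E_{\boldsymbol\nu}|O_N((1,\dots,1),\boldsymbol\nu)-O_\infty|$. This function is Lipschitz in operator norm, uniformly in $N$. Extend it to all matrices with the same Lipschitz constant. Since the program is symmetric,
\[
\Psi_N(T^S)=\E_{\boldsymbol\nu}\bigl|O_N(S,\boldsymbol\nu S)-O_\infty\bigr|\qquad\text{when }\|T\|\le3 .
\]
Take $\theta$ from Lemma~\ref{rigidity} with $r/2$ in place of $r$, and then take $\hat S$ as in \eqref{reference}. With high probability, every $S\in\cL_\theta$ satisfies $\Psi_N(T^S)\le\Psi_N(T^{\hat S})+r/2\le r$, as required.

\end{document}
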